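# A substitute for the Hopf–Cole transform: sharp $L^p$ time reversal and viscous Hamilton–Jacobi equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that time reversal of a stationary diffusion multiplies the $L^p$ norm of its drift by at most Burkholder's constant $p^*-1$, and that this is sharp. This answers a question on Fokker–Planck equations recorded by Bogachev, Popova and Shaposhnikov. We use the inequality in place of the Hopf–Cole transform for viscous Hamilton–Jacobi equations with non-quadratic Hamiltonian. We obtain a two-sided, dimension-free Rayleigh principle for the generalized principal eigenvalue with an arbitrary potential. We also settle uniqueness for the subquadratic ergodic and Cauchy problems without growth assumptions. A linear version of the method gives the norm of the Beurling–Ahlfors operator on forms in every dimension.

## 1. Introduction and results

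Let $m>1$, $p=m/(m-1)$, $p^*=\max\{p,m\}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Consider the ergodic problem

$$\lambda+F[\phi]=f,\qquad F[\phi]:=-\Delta\phi+b\cdot\nabla\phi+\tfrac1m|\nabla\phi|^m. \tag{EP}$$

Its generalized principal eigenvalue $\lambda_{\max}(f)$ is the supremum of the $\lambda$ for which a subsolution exists. Chasseigne and Ichihara [CI1, CI2] found the asymptotics of $\lambda_{\max}(\beta V)$ as $\beta\to\infty$ when $b$ and $V$ are given by radial powers near infinity.

For $m=2$, the Hopf–Cole substitution $e^{-\phi/2}$ makes (EP) linear, so that spectral theory applies to general potentials. For $m\ne2$ there is no such transformation, and the theory has largely relied on explicit barriers and growth conditions. We supply a substitute.

### The main inequality

Problem (EP) is dual to minimizing $\int(\frac1p|\xi|^p+f)\,d\mu$ over controls $\xi$ and their invariant measures $\mu$. Our main theorem concerns all such pairs.

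**Theorem 1.** *Let $1<p<\infty$ and let $U\in C^1(\mathbb R^N)$ be convex. Let $\mu$ be a probability measure with $\xi,\nabla U\in L^p(\mu;\mathbb R^N)$ and*

$$\int\big(\Delta\varphi+(\xi-\nabla U)\cdot\nabla\varphi\big)\,d\mu=0\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^N). \tag{1.1}$$

*Then $\mu=\rho e^{-U}dx$ with $\rho^{1/p}\in W^{1,p}_{\rm loc}$, and $v=\nabla\rho/\rho$ satisfies*

$$\|2v-\xi\|_{L^p(\mu)}\le(p^*-1)\|\xi\|_{L^p(\mu)},\qquad\text{hence}\qquad \|v\|_{L^p(\mu)}\le\frac{p^*}2\|\xi\|_{L^p(\mu)}. \tag{1.2}$$

*For $N\ge2$ the constant $p^*-1$ is optimal, already when $U=0$.*

The field $2v-\xi$ is the control that produces the time-reversed process. The case $p=2$ goes back to Bogachev and Röckner [BR]. For $p>2$, integrability of $v$ was known under additional conditions on the drift at infinity [MPR, BKRS]. Bogachev, Popova and Shaposhnikov [BPS] showed that no such estimate holds for $p=1$. They recorded the other cases $p\neq2$ as unknown, even for $U=0$.

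### The principal eigenvalue

Let $\Omega\subset\mathbb R^N$ be any domain, let $b=\nabla U$ with $U\in C^1(\mathbb R^N)$ convex, and put $d\gamma=e^{-U}dx$. This includes $b=0$ and the inward drifts $|x|^{\delta-1}x$ ($\delta>0$) and $x/\langle x\rangle$. Define $\lambda_{\max}(f)\in[-\infty,\infty)$ using distributional subsolutions in $W^{1,m}_{\rm loc}(\Omega)$; see Remark 4.1 for classical ones. Let

$$\Lambda(f)=\inf\Big\{\int\big(p^{p-1}|\nabla\zeta|^p+f|\zeta|^p\big)d\gamma:\ \zeta\in C_c^\infty(\Omega),\ \int|\zeta|^pd\gamma=1\Big\}$$

be the principal eigenvalue of the weighted $p$-Laplacian with potential $f$.

**Theorem 2.** *For every $f\in C(\Omega)$,*

$$\kappa^{-1}\Lambda(\kappa f)\le\lambda_{\max}(f)\le\Lambda(f),\qquad \kappa=(p^*/2)^p .$$

The constant does not depend on $N$, $\Omega$, $U$ or $f$. For $m=2$ we have $\kappa=1$, which is the Hopf–Cole identity. We do not claim that $\kappa$ is optimal for other $m$. Two consequences are immediate.

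* If $V\ge0$, then $\kappa^{-1}\Lambda(\beta V)\le\lambda_{\max}(\beta V)\le\Lambda(\beta V)$ for all $\beta\ge0$.
* For $V$ of any sign, the critical coupling $\sup\{\beta\geq0:\lambda_{\max}(\beta V)\ge0\}$ lies in $[\beta_H/\kappa,\beta_H]$. Here $\beta_H$ is the best constant in the Hardy inequality $-\beta\int V|\zeta|^pd\gamma\le p^{p-1}\int|\nabla\zeta|^pd\gamma$.

The upper bound in Theorem 2 is the usual test function argument, used in [CI2]. The lower bound is new. The closest earlier result is the solvability criterion of Hansson, Maz'ya and Verbitsky [HMV], for $b=0$ and data of one sign.

### Uniqueness without growth conditions

In the next two theorems $b=0$ and $\Omega=\mathbb R^N$.

**Theorem 3.** *Let $m>1$, $f\in C(\mathbb R^N)$ and $\lambda<\liminf_{|x|\to\infty}f$. Let $\phi,\psi\in C^2(\mathbb R^N)$, with $\phi$ bounded below, satisfy*

$$\lambda+F[\phi]\ge f\ge\lambda'+F[\psi],\qquad\lambda'\ge\lambda .$$

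*Then $\lambda'=\lambda$ and $\psi-\phi$ is constant.*

Together with the existence theorem [BM, Theorem 2.6], this shows that for **every** coercive, locally Lipschitz $f$, (EP) has exactly one solution bounded below, up to additive constants.

This was known for $m\ge2$ [BM]. For $m<2$ it was known for $f$ of power growth [I, BM], and then under the condition $|\nabla f|\le C(1+|f|^{2-1/m})$ by Arapostathis, Biswas and Caffarelli [ABC]. The uniqueness results of [QR] need the same condition.

**Theorem 4.** *Let $1<m<2$ and let $f\in C(\mathbb R^N\times[0,T])$ be bounded below. Let $u,w\in C(\mathbb R^N\times[0,T])\cap C^{2,1}(\mathbb R^N\times(0,T])$ satisfy*

$$\partial_tu+F[u]\le f\le\partial_tw+F[w].$$

*If $w$ is bounded below and $u\le w$ at $t=0$, then $u\le w$ everywhere.*

For $m>2$, comparison with arbitrary growth is due to Barles, Quaas and Rodríguez-Paredes [BQR]. The subquadratic uniqueness problem is stated as open in [QR].

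### A linear by-product

Let $\mathcal S=(dd^*-d^*d)(dd^*+d^*d)^{-1}$ be the Beurling–Ahlfors operator on $k$-forms in $\mathbb R^N$, $1\le k\le N-1$.

**Theorem 5.** *For $1<p<\infty$, $\|\mathcal S\|_{L^p\to L^p}\le p^*-1$.*

This is the sharp bound conjectured by Iwaniec and Martin [IM]. Hytönen [H] proved the bound $(N/2+1)(p^*-1)$. The planar case, Iwaniec's conjecture, was recently proved by Agazzi et al. [A+], and we do not use their result. We know of no earlier proof for $N\ge3$, but [A+] is the first of a series whose later parts may overlap with Theorem 5. Theorems 1–4 do not depend on Theorem 5.

### Method

For $p=2$ one proves Theorem 1 by testing (1.1) with $\log\rho$. We test instead with the Lipschitz function $g$ for which $e^g$ is closest to $\rho$ in relative entropy.

Projection onto Lipschitz functions, and the use of their invariance under the linear flow, go back to Brezis and Stampacchia [BS]. Ouyang, Spector and Stockdale [OSS] recently used a different variational inequality to replace the Calderón–Zygmund decomposition. The special function and integral formulas in Section 2 come from Burkholder [Bu], Šverák, and Baernstein and Montgomery-Smith; see [BMS].

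## 2. Burkholder's function

For vectors $x,y$ in a Euclidean space and $t\ge0$, put $r=|x|+|y|$ and

$$L_t(x,y)=\begin{cases}(|x|^2-|y|^2)/t,& r<t,\\ 2|x|-t,& r\ge t.\end{cases}$$

This function is globally Lipschitz and positively $1$-homogeneous in $(t,x,y)$. Also $|L_t|\le2r$ and $t|L_t|\le2r^2$.

**Lemma 2.1.** *Let $t>0$ and $|a|\le t/2$. If $|a|=t/2$ or $2a=x+y$, then*

$$4a\cdot(x-a)\le tL_t(x,y).$$

*Proof.* We always have $tL_t\ge2t|x|-t^2$, because $|y|^2\le(t-|x|)^2$ when $r<t$. This settles the case $|a|=t/2$.

If $2a=x+y$, the left side is $|x|^2-|y|^2$, so equality holds when $r<t$. When $r\ge t$ we have $|y|\ge t-|x|$. We also have $|y|\ge|x|-t$, since $|x+y|\le t$. Hence $|x|^2-|y|^2\le2t|x|-t^2$. ∎

Put $B_p(x,y)=\big((p^*-1)|x|-|y|\big)r^{p-1}$ and

$$M_t(x,y)=L_t(y,x)+\frac{|x|^2-|y|^2}{t}=\frac{|x|^2-(|y|-t)^2}{t}\,\mathbf 1_{\{t\le r\}}.$$

Direct integration gives

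$$\int_0^\infty t^{p-2}L_t\,dt=\frac{2B_p}{p(2-p)}\quad(1<p<2),\qquad \int_0^\infty t^{p-2}M_t\,dt=\frac{2B_p}{p(p-1)(p-2)}\quad(p>2). \tag{2.1}$$

The integrals of the absolute values are at most $C_pr^p$. We also use Burkholder's elementary inequality [Bu]:

$$p(1-1/p^*)^{p-1}B_p(x,y)\le(p^*-1)^p|x|^p-|y|^p. \tag{2.2}$$

**Lemma 2.2.** *Let $\nu$ be $\sigma$-finite and $X,Y\in L^1(\nu)\cap L^p(\nu)$. Suppose that $\int L_t(X,Y)\,d\nu\ge0$ and $\int L_t(Y,X)\,d\nu\ge0$ for all $t>0$. Then $\|Y\|_p\le(p^*-1)\|X\|_p$.*

*Proof.* For $p<2$, use (2.1), Fubini's theorem and (2.2).

For $p\ge2$, multiply both hypotheses by $t$ and let $t\to\infty$. Dominated convergence gives $\|X\|_2=\|Y\|_2$, which settles $p=2$. It also gives $\int M_t(X,Y)\,d\nu\ge0$, so (2.1) and (2.2) settle $p>2$. ∎

## 3. Proof of Theorem 1

### Entropic Lipschitz truncation

In the next lemma, $\gamma$ is one of two measures:

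* $e^{-U}dx$ on $\mathbb R^N$, with $U$ smooth and $cI\le D^2U\le CI$ for some $c>0$;
* Lebesgue measure on a flat torus, with $U=0$.

**Lemma 3.1.** *Let $\rho\ge0$ be smooth, compactly supported and not identically zero, and let $\ell>0$. The functional $\int(e^g-g\rho)\,d\gamma$ has a minimizer $g$ among $\ell$-Lipschitz functions. With $E=\{e^g\ne\rho\}$:*

1. *$|\nabla g|=\ell$ a.e. in $E$, and $\nabla g=\nabla\log\rho$ a.e. outside $E$;*
2. *$\int_Ee^g\,d\gamma=\int_E\rho\,d\gamma$;*
3. *$\int|\nabla g|^2\rho\,d\gamma\le\int\nabla g\cdot\nabla\rho\,d\gamma$.*

*Proof.* Since $|g(x)-g(0)|\le\ell|x|$, the functional is at least $c_1e^{g(0)}-c_2g(0)-c_3$ with $c_1,c_2>0$. A minimizer therefore exists, by Arzelà–Ascoli and dominated convergence. The constraint is convex, so

$$\int(k-g)(\rho-e^g)\,d\gamma\le0\qquad\text{for every $\ell$-Lipschitz }k. \tag{3.1}$$

Taking $k=g\pm1$ gives (2).

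Let $B$ be a small ball on which $\rho>e^g$. Define $k=g$ outside $B$, and

$$k(x)=\min_{y\in\partial B}\big(g(y)+\ell|x-y|\big)\qquad\text{in }B.$$

Then $k$ is $\ell$-Lipschitz and $k\ge g$, so (3.1) forces $k=g$. Thus every $x\in B$ is an endpoint of a segment on which $g$ has slope $\ell$. Hence $|\nabla g|=\ell$ at every point of $B$ where $g$ is differentiable.

Where $\rho<e^g$, argue in the same way with $\max_{y\in\partial B}(g(y)-\ell|x-y|)$. Outside $E$, the locally Lipschitz functions $e^g$ and $\rho$ coincide, so their gradients coincide a.e. This proves (1).

Let $P_s$ be the semigroup of the diffusion $dX=-\nabla U(X)\,ds+\sqrt2\,dW$. It is symmetric on $L^2(\gamma)$, with Dirichlet form $\int\nabla g\cdot\nabla k\,d\gamma$ on $H^1(\gamma)$. Since $U$ is convex, the distance between two solutions driven by the same noise does not increase. Hence $P_sg$ is $\ell$-Lipschitz.

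Both $g$ and $\rho-e^g$ belong to $H^1(\gamma)$. Take $k=P_sg$ in (3.1), divide by $s$ and let $s\downarrow0$. This gives

$$\int\nabla g\cdot\nabla\rho\,d\gamma\ \ge\ \int|\nabla g|^2e^g\,d\gamma .$$

By (1) and (2), the right side equals $\int|\nabla g|^2\rho\,d\gamma$. ∎

We will use the following fact. If $J\in L^1(\mathbb R^N;\mathbb R^N)$, $\operatorname{div}J=0$, $g$ is locally Lipschitz and $|J||\nabla g|\in L^1$, then

$$\int J\cdot\nabla g\,dx=0. \tag{3.2}$$

To see this, fix a smooth $0\le\chi_1\le1$ equal to $1$ on $B_1$ and to $0$ outside $B_2$, and put $\chi_R(x)=\chi_1(x/R)$. For bounded $g$, test with $\chi_Rg$ and let $R\to\infty$. The general case follows by truncating the values of $g$.

**Proposition 3.2.** *Let $U\in C^1(\mathbb R^N)$ be convex. Let $0\le n\in L^1\cap W^{1,1}_{\rm loc}$ satisfy $G:=\nabla n+n\nabla U\in L^1$, and let $J\in L^1$ be divergence free. Then*

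$$\int L_{tn(x)}(G+J,G-J)\,dx\ge0\qquad\text{for all }t>0 .$$

*Proof.* Since $L$ is Lipschitz, the integral is continuous under $L^1$ convergence of $(n,G)$, with $J$ fixed. Multiplying $n$ by $\chi_R$ and mollifying, we may assume $n\in C_c^\infty$. The case $n\equiv0$ is trivial.

We may also assume that $U$ is as in Lemma 3.1. Indeed, taking a Moreau envelope, mollifying and adding $\varepsilon|x|^2$ approximates $\nabla U$ uniformly on $\operatorname{supp}n$.

Apply Lemma 3.1 to $\rho=ne^U$ with $\ell=t/2$. Since $G=e^{-U}\nabla\rho$, part (3) and (3.2) give

$$\int\nabla g\cdot(G+J-n\nabla g)\,dx\ge0 .$$

It remains to check that, almost everywhere,

$$4\nabla g\cdot(G+J-n\nabla g)\le tL_{tn}(G+J,G-J).$$

Where $n>0$, this follows from part (1) and Lemma 2.1 with $a=\nabla g$, $x=(G+J)/n$ and $y=(G-J)/n$. Where $n=0$, it follows from $|\nabla g|\le t/2$. ∎

### Proof of (1.2)

*Step 1.* Suppose we already know that $\mu=n\,dx$ with $n\in W^{1,1}_{\rm loc}$ and $v=\nabla n/n+\nabla U\in L^p(\mu)$. By (1.1), the fields $J=\pm(\xi-v)n$ are divergence free. Proposition 3.2 and homogeneity give

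$$\int L_t(\xi,2v-\xi)\,d\mu\ge0,\qquad\int L_t(2v-\xi,\xi)\,d\mu\ge0 .$$

Lemma 2.2 now gives (1.2).

*Step 2.* We prove the regularity assumed in Step 1. Let $\eta_\varepsilon$ be the probability density proportional to $e^{-\langle x/\varepsilon\rangle}$, and set

$$n_\varepsilon=\mu*\eta_\varepsilon,\qquad \xi_\varepsilon=\frac{((\xi-\nabla U)\mu)*\eta_\varepsilon}{n_\varepsilon}.$$

This pair solves (1.1) with $U=0$, and $|\nabla n_\varepsilon|\le n_\varepsilon/\varepsilon$. Jensen's inequality gives $\|\xi_\varepsilon\|_{L^p(n_\varepsilon)}\le\|\xi-\nabla U\|_{L^p(\mu)}$.

By Step 1, $n_\varepsilon^{1/p}$ is bounded in $W^{1,p}(\mathbb R^N)$. By Rellich's theorem, $\mu=z^pdx$ for some $0\le z\in W^{1,p}$. Thus $n=z^p\in W^{1,1}$ and $\nabla n/n\in L^p(\mu)$, as required. ∎

### Sharpness

Suppose the first inequality in (1.2) holds with a constant $C$ for $N=2$ and $U=0$. By homogeneity it holds for finite measures.

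Let $Q=(0,1)^2$. Take real $u,w\in C_c^\infty(Q)$, extend them periodically, and put $J=(\partial_2w,-\partial_1w)$. Fix $0\le\zeta\in C_c^\infty$ with $\zeta=1$ on $Q$. For small $\varepsilon$ and $j\in\mathbb N$, set

$$n=\zeta^p+\varepsilon u(jx)\mathbf 1_Q,\qquad \xi n=\nabla n+\varepsilon jJ(jx)\mathbf 1_Q .$$

This pair solves (1.1). Divide the inequality by $\varepsilon j$, let $j\to\infty$, and then let $\varepsilon\to0$. We get $\|\nabla u-J\|_{L^p(Q)}\le C\|\nabla u+J\|_{L^p(Q)}$.

For $h=u-iw$ this says $\|\partial h\|_p\le C\|\bar\partial h\|_p$, and by scaling it holds for all $h\in C_c^\infty(\mathbb C)$. Lehto's lower bound for the Beurling transform [L] gives $C\ge p^*-1$. For $N>2$, take the product with a fixed Gaussian in the remaining variables; its contribution disappears as $j\to\infty$. ∎

## 4. Proof of Theorem 2

*Upper bound.* Test a subsolution with $|\zeta|^pe^{-U}$, where $\int|\zeta|^pd\gamma=1$:

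$$\lambda+\int\Big(p|\zeta|^{p-2}\zeta\nabla\zeta\cdot\nabla\phi+\tfrac1m|\zeta|^p|\nabla\phi|^m\Big)d\gamma\le\int f|\zeta|^pd\gamma. \tag{4.1}$$

By Young's inequality, the integrand on the left is at least $-p^{p-1}|\nabla\zeta|^p$. Hence $\lambda\le\Lambda(f)$.

*Lower bound.* Let $\lambda<\kappa^{-1}\Lambda(\kappa f)$ and let $Q\subset\Omega$ be compact. We claim that some $\phi\in C_c^\infty(\mathbb R^N)$ satisfies $\lambda+F[\phi]<f$ on $Q$.

Suppose not. Then the set

$$\{w\in C(Q):\ w>\lambda+F[\phi]-f\text{ on $Q$ for some }\phi\in C_c^\infty(\mathbb R^N)\}$$

does not contain $0$. It is open, convex, and stable under adding nonnegative functions. By Hahn–Banach, some probability measure $\mu$ on $Q$ is nonnegative on this set. Thus, for all $\phi$,

$$\int\big(\Delta\phi-\nabla U\cdot\nabla\phi-\tfrac1m|\nabla\phi|^m\big)d\mu\le A:=\lambda-\int f\,d\mu .$$

In particular $A\ge0$. Replacing $\phi$ by $s\phi$ and optimizing over $s\in\mathbb R$ gives

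$$\Big|\int(\Delta\phi-\nabla U\cdot\nabla\phi)\,d\mu\Big|\le(pA)^{1/p}\|\nabla\phi\|_{L^m(\mu)}.$$

By duality, (1.1) holds for some $\xi$ with $\int|\xi|^pd\mu\le pA$. Theorem 1 gives $\mu=\zeta^p\gamma$, where $\zeta\in W^{1,p}$ is supported in $Q$ and $p^{p-1}\int|\nabla\zeta|^pd\gamma\le\kappa A$. Approximating $\zeta$ in $W^{1,p}$ by mollification, we obtain

$$\Lambda(\kappa f)\le\kappa A+\kappa\int f\,d\mu=\kappa\lambda .$$

This contradiction proves the claim.

Now exhaust $\Omega$ by compact sets $Q_j$, and let $\phi_j$ be the corresponding subsolutions. By (4.1) and Young's inequality, $\nabla\phi_j$ is bounded in $L^m_{\rm loc}(\Omega)$. After subtracting constants, a subsequence converges weakly in $W^{1,m}_{\rm loc}$. By weak lower semicontinuity the limit is a subsolution. Hence $\lambda\le\lambda_{\max}(f)$. ∎

**Remark 4.1.** If $\Omega=\mathbb R^N$ and $b,f\in C^2$, the same bounds hold for the definition of $\lambda_{\max}$ by classical subsolutions used in [CI2]. The claim above gives a smooth subsolution on every ball. The standard construction by Dirichlet problems and interior gradient estimates then gives an entire classical solution; see [BM, proof of Theorem 2.1] and [CI1, Section 4].

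## 5. Proof of Theorem 3

As in [I, ABC], we use the invariant measure of the optimal control. The new point is that Theorem 1 allows us to integrate an arbitrary subsolution against it.

Put $\xi=-|\nabla\phi|^{m-2}\nabla\phi$, $\mathcal A=\Delta+\xi\cdot\nabla$ and $W=\phi+\varepsilon\langle x\rangle$. Then $W\to\infty$ at infinity, and

$$\mathcal AW\le\lambda-f-\tfrac1p|\xi|^p+\varepsilon(N+|\xi|). \tag{5.1}$$

For small $\varepsilon$, the right side is at most $-c(1+|f|+|\xi|^p)$ outside a compact set, with $c>0$.

Khasminskii's theorem [BKRS, Section 2.4] states that a locally bounded drift with such a Lyapunov function admits a probability solution $\mu=n\,dx$ of $\mathcal A^*\mu=0$, with $n$ continuous and positive.

Let $\Theta_j$ be smooth and concave, with $\Theta_j'=1$ on $(-\infty,j]$ and $\Theta_j'=0$ on $[j+1,\infty)$. Since $\Theta_j(W)$ is constant outside a compact set,

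$$0=\int\mathcal A\,\Theta_j(W)\,d\mu\le\int\Theta_j'(W)\,\mathcal AW\,d\mu .$$

As $\mathcal AW$ is bounded above, Fatou's lemma gives $\int\mathcal AW\,d\mu\ge0$. By (5.1), $f$ and $|\xi|^p$ are $\mu$-integrable. Letting $\varepsilon\to0$ gives

$$\int\big(f+\tfrac1p|\xi|^p\big)d\mu\le\lambda. \tag{5.2}$$

By Theorem 1, $v=\nabla n/n\in L^p(\mu)$. Test the inequality for $\psi$ with $\chi_R^pn$:

$$\int\chi_R^p\big(\lambda'-f+\tfrac1m|\nabla\psi|^m\big)d\mu+\int\chi_R^{p-1}\nabla\psi\cdot(\chi_Rv+p\nabla\chi_R)\,d\mu\le0 .$$

Young's inequality bounds $\int\chi_R^p|\nabla\psi|^md\mu$ uniformly for $R\ge1$. So $\nabla\psi\in L^m(\mu)$, and we may let $R\to\infty$.

By (3.2) with $J=(\xi-v)n$, we have $\int v\cdot\nabla\psi\,d\mu=\int\xi\cdot\nabla\psi\,d\mu$. Adding (5.2), we obtain

$$\lambda'-\lambda+\int\big(\tfrac1m|\nabla\psi|^m+\xi\cdot\nabla\psi+\tfrac1p|\xi|^p\big)d\mu\le0 .$$

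The integrand is nonnegative and vanishes only where $\nabla\psi=\nabla\phi$. Since $n>0$, the theorem follows. ∎

## 6. Proof of Theorem 4

### A parabolic version of Theorem 1

**Proposition 6.1.** *Let $p>2$. Let $(\sigma_s)_{0\le s\le\tau}$ be a narrowly continuous family of nonnegative integrable functions solving, in distributions,*

$$\partial_s\sigma=\Delta\sigma-\operatorname{div}(\xi\sigma)-q\sigma,\qquad\sigma_0=\zeta^p, \tag{6.1}$$

*where $q\ge0$ and $0\le\zeta\in C_c^\infty(\mathbb R^N)$. Write $\|\cdot\|$ for the norm of $L^p(\sigma\,dx\,ds)$, and assume $\|\xi\|+\|q\|<\infty$. Then $\nabla\sigma=v\sigma$ with*

$$\|v\|\le C(1+\|\xi\|+\|q\|),$$

*where $C$ depends only on $p$, $\zeta$ and an upper bound for $\tau$.*

*Proof. Reductions.* For $-1\le s\le0$, put $\sigma_s=(\zeta+|s|e^{-\langle x\rangle})^p$. This solves the equation with $\xi=\nabla\log\sigma$ and $q=-\partial_s\log\sigma\ge0$, both in $L^p(\sigma)$. After shifting time, we may therefore assume instead that $|\nabla\sigma_0|\le\ell_0\sigma_0$ for some $\ell_0\ge1$. The total mass is nonincreasing.

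Next, periodize $\sigma$, $\xi\sigma$ and $q\sigma$ with a large period, mollify them in $x$, and add a small positive constant to $\sigma$. These operations preserve the equation and the bound $|\nabla\sigma_0|\le\ell_0\sigma_0$. By Jensen's inequality they do not increase $\|\xi\|$ or $\|q\|$.

The conclusion is equivalent to

$$\Big|\iint\sigma\operatorname{div}\Phi\Big|\le C(1+\|\xi\|+\|q\|)\,\|\Phi\|_{L^m(\sigma)}\qquad(\Phi\in C_c^\infty),$$

which passes to the limit. So we may work on a torus, with $\sigma$ positive, smooth in $x$ and absolutely continuous in $s$. Our constants will not depend on the torus.

*The entropy.* For $\ell\ge\ell_0$ let

$$D(s)=\min_{\operatorname{Lip}g\le\ell}\int\big(\sigma_s\log\sigma_s-\sigma_sg-\sigma_s+e^g\big)dx .$$

Then $D\ge0$ and $D(0)=0$. The minimizer $g$ is that of Lemma 3.1. It is bounded uniformly in $s$, by part (2), so $D$ is absolutely continuous. Freezing $g$ gives a function of $s$ that touches $D$ from above. Hence, for a.e. $s$,

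$$D'=\int(\log\sigma-g)\,\partial_s\sigma=\int(v-\nabla g)\cdot(\xi-v)\,\sigma+\int(g-\log\sigma)\,q\sigma. \tag{6.2}$$

Put $\hat\xi=2v-\xi$ and $t=2\ell$. To the first term on the right of (6.2), add $\int\nabla g\cdot(v-\nabla g)\sigma$, which is nonnegative by Lemma 3.1(3). By Lemma 2.1, the sum is

$$\int\Big(\tfrac14(|\xi|^2-|\hat\xi|^2)+\nabla g\cdot(\hat\xi-\nabla g)\Big)\sigma\le\frac t4\int M_t(\xi,\hat\xi)\,\sigma .$$

For the second term, parts (1) and (3) of Lemma 3.1 give $\ell\int_E\sigma\le\int_E|v|\sigma$. By Hölder's inequality, $\int_E\sigma\le\ell^{-p}\int|v|^p\sigma$. Since $z^m\le e^z$ for $z\ge0$, part (2) gives

$$\int(g-\log\sigma)_+^m\,\sigma\le\int_Ee^g=\int_E\sigma\le\ell^{-p}\int|v|^p\sigma .$$

Integrate (6.2) in $s$ and use Hölder's inequality again:

$$0\le\frac t4\iint M_t(\xi,\hat\xi)\,\sigma+(t/2)^{1-p}\|v\|^{p-1}\|q\|\qquad(t\ge2\ell_0).$$

Multiply by $t^{p-3}$ and integrate over $t\ge2\ell_0$. Apply (2.1) and (2.2), using $t|M_t|\le r^2$ on the omitted interval $(0,2\ell_0)$. This gives

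$$\|\hat\xi\|^p\le(p-1)^p\|\xi\|^p+C(\|\xi\|+\|\hat\xi\|)^2+C\|v\|^{p-1}\|q\| .$$

All these norms are finite, $p>2$, and $2v=\xi+\hat\xi$. Young's inequality finishes the proof. ∎

### The comparison principle

Here $p>2$. Adding $C+Ct$ to $u$ and $w$, we may assume $f\ge0$ and $w\ge1$.

We may also assume $u\ge0$. Indeed, let $\Theta\ge0$ be smooth and convex, with $0\le\Theta'\le1$ and $\Theta(z)=z$ for $z\ge1$. Then $\Theta(u)\ge u$ is a subsolution that lies below $w$ initially.

It suffices to compare $u$ and $w$ at the final time. We use the variable $s=T-t$, so that $u\le w$ at $s=T$ and we must prove it at $s=0$.

*Step 1: a nearly optimal diffusion.* Fix $\varepsilon>0$. Choose a smooth field $\xi$ on $\mathbb R^N\times[0,T)$ so close to $-|\nabla w|^{m-2}\nabla w$ that $\mathcal D=\partial_s+\Delta+\xi\cdot\nabla$ satisfies

$$\mathcal Dw\le\varepsilon-f-\tfrac1p|\xi|^p .$$

The subsolution inequality reads $\mathcal Du\ge\frac1m|\nabla u|^m+\xi\cdot\nabla u-f$.

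Let $dX=\xi\,ds+\sqrt2\,dW$ have initial probability density $\zeta^p$, where $0\le\zeta\in C_c^\infty$. Itô's formula for $w$, stopped on leaving large balls, bounds $\mathbb E\int|\xi|^pds$. So $X$ does not explode before time $T$. Its density $\rho$ is smooth and positive for $0<s<T$. By Fatou's lemma, for $\tau<T$,

$$\int w(\cdot,\tau)\rho_\tau+\int_0^\tau\!\!\int\big(f+\tfrac1p|\xi|^p\big)\rho\le\int w(\cdot,0)\zeta^p+\varepsilon T. \tag{6.3}$$

*Step 2: cutoffs adapted to the diffusion.* For $R\ge1$ choose $\tau=\tau_R<T$, with $\tau_R\to T$, such that $u\le w+1/R$ on $B_{2R}\times\{\tau\}$.

In this step, redefine $\xi=0$ on $(\tau,\tau+1]$ and continue $X$ and $\rho$ accordingly. By Proposition 6.1, the fields $v=\nabla\log\rho$ and $\hat\xi=2v-\xi$ are bounded in $L^p(\rho\,dx\,ds)$ on $(0,\tau+1)$, uniformly in $R$.

The function

$$H=1-\tfrac12(1-\chi_R)\big(1-(s-\tau)_+\big)$$

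takes values in $[\frac12,1]$. It satisfies $|\mathcal DH|\le C_0\langle\xi\rangle\mathbf 1_{\{|x|\ge R\}}$, with $C_0$ independent of $R$. Put $q=2C_0\langle\xi\rangle(1-\chi_{R/2})$, so that $\mathcal DH\le qH$.

Let $h$ be the solution of

$$\mathcal Dh=qh,\qquad h(\cdot,\tau+1)=1,$$

obtained as the increasing limit of the solutions on large balls with zero lateral data. The maximum principle gives $0<h\le H$. The Feynman–Kac formula gives

$$\sup_s\int(1-h)\rho\,dx\le\iint q\rho\longrightarrow0\qquad(R\to\infty). \tag{6.4}$$

The limit holds because $q$ is bounded in $L^p(\rho)$ and vanishes on $B_{R/2}$, while $\mathbb E|X_s|$ is uniformly bounded.

Direct differentiation shows that

$$-\partial_s(\rho h)=\Delta(\rho h)-\operatorname{div}(\hat\xi\rho h)-q\rho h .$$

Follow $\rho$ forward from time $0$ to time $\tau+1$, and then follow $\rho h$ backward to time $0$. The two pieces match because $h(\cdot,\tau+1)=1$. Together they solve an equation of the form (6.1), with coefficients bounded in $L^p$ uniformly in $R$.

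Proposition 6.1 therefore bounds $\nabla\log(\rho h)$ in $L^p(\rho h)$. Subtracting $v$ and using $h\le1$, we get

$$\iint|\nabla h|^p\rho\le\iint|\nabla\log h|^p\rho h\le C. \tag{6.5}$$

For $s\le\tau$ put $\theta=(2h-1)_+^p$. This is a convex, nondecreasing $C^2$ function of $h$. Hence

$$\mathcal D\theta\ge0,\qquad0\le\theta\le\mathbf 1_{B_{2R}},\qquad|\nabla\theta|\le2p\,\theta^{1/m}|\nabla h|,\qquad1-\theta\le2p(1-h).$$

*Step 3: conclusion.* Apply Itô's formula to $u\theta$ and use $u\,\mathcal D\theta\ge0$:

$$\int(u\theta)(\cdot,0)\zeta^p+\int_0^\tau\!\!\int\Big[\theta\big(\tfrac1m|\nabla u|^m+\xi\cdot\nabla u-f\big)+2\nabla\theta\cdot\nabla u\Big]\rho\le\int w(\cdot,\tau)\rho_\tau+\frac1R. \tag{6.6}$$

By (6.3), (6.5) and Young's inequality, $\int_0^\tau\!\int\theta|\nabla u|^m\rho$ is bounded uniformly in $R$. By (6.4) and Fatou's lemma, $\nabla u\in L^m(\rho\,dx\,ds)$ on $(0,T)$.

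Extend $\nabla\theta$ by zero for $s>\tau$. It is bounded in $L^p(\rho)$, and by (6.4) it tends to zero in distributions. So it tends to zero weakly in $L^p(\rho)$, and $\iint\nabla\theta\cdot\nabla u\,\rho\to0$.

Adding (6.3) to (6.6) and letting $R\to\infty$ gives

$$\int(u-w)(\cdot,0)\,\zeta^p+\int_0^T\!\!\int\big(\tfrac1m|\nabla u|^m+\xi\cdot\nabla u+\tfrac1p|\xi|^p\big)\rho\le\varepsilon T .$$

The second term is nonnegative. Since $\varepsilon$ and $\zeta$ are arbitrary, $u\le w$ at $s=0$. ∎

## 7. Proof of Theorem 5

By density, it suffices to treat forms $\omega$ whose Fourier transform lies in $C_c^\infty(\mathbb R^N\setminus\{0\})$. Then

$$\omega=du+J,\qquad\mathcal S\omega=du-J,$$

where $u$ and $J$ are Schwartz forms and $d^*J=0$. The Lipschitz extension used in Lemma 3.1 is not available for forms, so we penalize the constraint.

Fix $t=2\ell>0$, and let $\Phi(z)=\frac12(|z|-\ell)_+^2$ and $A=\nabla\Phi$. Then $z-A(z)$ is the projection of $z$ onto the ball of radius $\ell$. Consequently

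$$|A(z)-A(z')|^2\le(A(z)-A(z'))\cdot(z-z'). \tag{7.1}$$

For $\varepsilon>0$, let $g$ minimize

$$\tfrac12\|g-u\|_2^2+\varepsilon^{-1}\int\Phi(dg)$$

over $(k-1)$-forms in $L^2$, where the integral is $+\infty$ unless $dg\in L^2_{\rm loc}$. The integral is a convex, lower semicontinuous functional. So $u\mapsto g$ is a proximal map, and hence is $1$-Lipschitz in $L^2$. It commutes with translations, so $g\in H^1$.

Comparison with the zero form, and the Euler–Lagrange equation, give

$$\|A(dg)\|_2^2\le\varepsilon\|u\|_2^2,\qquad d^*A(dg)=\varepsilon(u-g). \tag{7.2}$$

Let $\delta_y$ denote the difference operator for translation by $y$. Apply $\delta_y$ to the equation in (7.2) and test with $\delta_yg$. By (7.1),

$$\|\delta_yA(dg)\|_2^2\le\varepsilon\int\delta_y(u-g)\cdot\delta_yg\le\tfrac\varepsilon4\|\delta_yu\|_2^2 .$$

Thus $A(dg)\in H^1$.

The gradient of an $H^1$ function vanishes a.e. on its zero set. Apply this first to $A(dg)$ and then to $u-g$. We find that $u=g$, and hence $du=dg$, a.e. on $\{|dg|\le\ell\}$. So $a=dg-A(dg)$ satisfies the hypothesis of Lemma 2.1 a.e., both for $(x,y)=(\omega,\mathcal S\omega)$ and for $(x,y)=(\mathcal S\omega,\omega)$.

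Next, $d(e^{-sd^*d}g)=e^{s\Delta}dg$, where the heat semigroup acts on each component. By Jensen's inequality, replacing $g$ by $e^{-sd^*d}g$ does not increase $\int\Phi(dg)$. Minimality gives $\|e^{-sd^*d}g-u\|_2^2\ge\|g-u\|_2^2$. Differentiating at $s=0$, we obtain

$$\int dg\cdot(du-dg)\ge0 .$$

In particular $\|dg\|_2\le\|du\|_2$. Since $\int dg\cdot J=0$, the first bound in (7.2) yields

$$\int a\cdot(du\pm J-a)\ge-C\sqrt\varepsilon\qquad(0<\varepsilon\le1).$$

Apply Lemma 2.1 and let $\varepsilon\to0$. We get $\int L_t(\omega,\mathcal S\omega)\ge0$ and $\int L_t(\mathcal S\omega,\omega)\ge0$. Lemma 2.2 completes the proof. ∎
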